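\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dist}{dist}

\title{Collapsing to Alexandrov spaces without essential singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact Alexandrov space all of whose spaces of directions have radius $>\pi/2$. We prove that every Alexandrov space of given dimension and lower curvature bound that is close enough to $X$ is a fiber bundle over $X$, with a uniformly Lipschitz and co-Lipschitz projection. The singular points of $X$ need not be isolated, the collapsing space is arbitrary, and the constant $\pi/2$ is sharp. This solves two problems of Fujioka.
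\end{abstract}

\maketitle

\section{Introduction}

A basic question in collapsing theory is when a space close to a lower dimensional one is a fiber bundle over it. Seifert fibrations show that the limit must have some regularity.

Let $n$-dimensional Alexandrov spaces $M_j$ with a common lower curvature bound converge to a compact $k$-dimensional space $X$. Yamaguchi \cite{Y1} obtained a bundle when all the spaces are Riemannian manifolds. He conjectured the same when every point of $X$ is $(k,\delta)$-strained \cite{Y2}. Fujioka \cite{F1} obtained such a bundle under a lower bound for the volumes of the spaces of directions of $M_j$, and Jiang--Yao \cite{JY} recently removed that bound for spaces without boundary. In \cite{F2}, Fujioka allowed finitely many exceptional points that are \emph{weakly $k$-strained}, that is, have $k+1$ pairwise obtuse directions. There $M_j$ is either Riemannian or satisfies the volume bound. If $X$ only has no proper extremal subsets, Perelman \cite{P4} obtained a weak form of Serre fibration.

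Following \cite{SY}, we call $p\in X$ an \emph{essential singular point} if the radius $\min_\xi\max_\eta|\xi\eta|$ of $\Sigma_p$ is at most $\pi/2$. Let $X^\circ$ be the set of all other points. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a compact $k$-dimensional Alexandrov space without essential singular points. For any $n\ge k$ and $\e>0$ there is $L$ with the following property. Every $n$-dimensional Alexandrov space $M$ sufficiently close to $X$ admits a locally trivial fibration $f:M\to X$ that is $\e$-close to the Gromov--Hausdorff approximation, $L$-Lipschitz, and $L^{-1}$-open.
\end{thm}

We prove a local version, valid for every limit space.

\begin{thm}\label{local}
Let $X$ be any compact Alexandrov space. Then $X^\circ$ is open. For any open $U$ with $\bar U\subset X^\circ$, the conclusion of Theorem \ref{main} holds over $U$. That is, there is a proper locally trivial fibration $f:\hat U\to U$ with the stated properties holding locally, where $\hat U\subset M$ is open and contains every point lying over a point at distance $>\e$ from $X\setminus U$.
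\end{thm}

The next corollary contains both main theorems of \cite{F2} and solves both problems posed there, for arbitrary Alexandrov spaces $M$.

\begin{cor}\label{cor}
Theorem \ref{main} applies if every point of $X$ is weakly $k$-strained. It also applies if $k=2$ and every space of directions is a circle of length $>\pi$.
\end{cor}

Our hypothesis is much weaker than being weakly $k$-strained. For example, the vertex of the cone over a round sphere of radius $\rho\in(1/2,3/4]$ is not essential, yet it has no three pairwise obtuse directions.

The constant $\pi/2$ is sharp for every $k\ge2$. Let $\mathbb Z_2$ act on $T^2\times S^1$ by $-1$ and a half turn, and shrink the circle. The flat manifolds $T^{k-2}\times(T^2\times S^1)/\mathbb Z_2$ collapse to $T^{k-2}\times(T^2/\pm1)$, whose spaces of directions have radius $\ge\pi/2$. A bundle with one-dimensional fiber and aspherical total space would force $\pi_3$ of the base to vanish, which it does not.

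The proof has three parts. First we show that every blow-up of $M$, at any point and any scale, has a submetry onto a $k$-dimensional space, described by one fixed collection of distance functions. Next we construct a map $M\to X$ that is bi-Lipschitz on all these quotients. The averaging used in \cite{F1,F2,JY} is replaced here by Sullivan's Lipschitz topology \cite{Su}. Finally we show that any such map is locally trivial, using a Baire category argument and Perelman's strictly concave functions \cite{P2}. In the noncollapsing case, Lebedeva \cite{Le} has announced bi-Lipschitz stability in general, and also that spaces without proper extremal subsets are Lipschitz manifolds. We do not use \cite{JY} or \cite{Le}.

We do not reach Perelman's hypothesis. It agrees with ours for $k\le2$ but is weaker for $k\ge3$: an edge whose cone angle is $\le\pi$ only along a proper subarc contains essential singular points but is not extremal.

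\begin{prob}
Does Theorem \ref{main} hold for all Alexandrov spaces $M$ if $X$ only has no proper extremal subsets?
\end{prob}

Sections \ref{nac} and \ref{pre} fix the conventions and recall known results. Section \ref{blow} treats blow-ups, and Section \ref{glue} the gluing of charts. The main theorems are proved in Section \ref{prf}, using a criterion for local triviality deferred to Section \ref{triv}.

\section{Notation and conventions}\label{nac}

Alexandrov spaces have curvature $\ge-1$ and may have boundary. For a pair of points $x,y$ we write $d=|xy|$ and $\Delta u=u(y)-u(x)$. Inequalities between vectors are componentwise, and $\max s$ is the largest component of $s$. The letters $c,C$ denote positive constants, and $\varkappa$ denotes an error that tends to $0$ with the small parameters involved.

In Sections \ref{blow}--\ref{prf} we fix a sequence $M_j\to X$ and a nonprincipal ultrafilter, and we drop the index $j$. Thus points, subsets and maps of $M$, as well as numbers, are sequences. Assertions hold for almost all $j$, and limits are taken along the ultrafilter. A \emph{constant} does not depend on $j$, and a \emph{scale} is a positive number $r=o(1)$. A lift of $p\in X$ is denoted by $\hat p$.

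By \emph{saturation} we mean the diagonal principle: countably many conditions, each required for almost all $j$, can be met simultaneously if any finitely many can. We use two consequences. If a property monotone in $L$ holds at each element of a given sequence of sets for some constant $L$, then one $L$ works for all of them. If an error is $o(1)$ whenever some quantity is $o(1)$, then it is as small as we wish whenever that quantity is below a small constant.

\section{Preliminaries}\label{pre}

See \cite{BGP,AKP,Pet} for the basics. Every direction starts a unit speed \emph{quasigeodesic} defined for all positive time, and every shortest path extends to one. Distance functions obey the same concavity inequalities along quasigeodesics as along shortest paths \cite{Pet}. The \emph{radial curve} from $x$ through $y$ is a $1$-Lipschitz curve $\gamma(t)$, $t\ge|xy|$, that starts at $y$ and depends continuously on $y$. In the model triangle with sides $|ax|$, $t$, $|a\gamma(t)|$, the angle opposite the last side is at most $\tilde\angle axy$ \cite[Ch.~16]{AKP}.

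Call a function $u$ on a nonnegatively curved space \emph{distance-like} if $u=a+\dist(\cdot,\{u\le a\})$ on $\{u>a\}$ for all $a\in\R$. It is then concave along quasigeodesics. Moreover $d_yu=-\max_{\xi\in\Xi}\langle\xi,\cdot\rangle$, where $\Xi$ consists of the directions of the rays on which $u$ has slope $-1$.

Let $\nu_m(\theta)=O(\theta^{2-m})$ be the largest number of points with mutual distances $>\theta$ in the $\theta$-neighborhood of an equator of $S^{m-1}$. Let $\Sigma$ have curvature $\ge1$ and dimension $\le m-1$. It has a noncontracting map to $S^{m-1}$ preserving the distance from any given point \cite[\S10]{BGP}. This gives the following.

\begin{lem}\label{count}
If $\Sigma$ contains more than $\nu_m(\theta)$ points $\xi_i$ with mutual distances $>\theta$, then $\dim\Sigma=m-1$, and $\max_i|\cos|w\xi_i||\ge\sin\theta$ for every $w\in\Sigma$. If $\dim\Sigma=m-1$, then any given ball contains such points for all small $\theta$.
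\end{lem}

The radius sphere theorem \cite{GP} states that $\Sigma$ is homeomorphic to a sphere if its radius exceeds $\pi/2$. By Perelman's conical neighborhood theorem, a point of $X^\circ$ therefore has a Euclidean neighborhood.

An \emph{MCS space} is locally an open cone over a compact MCS space of one dimension less; the induction starts with the empty set. A map to $\R^m$ is \emph{trivial at $x$} if near $x$ it is topologically a projection $S\times\R^m\to\R^m$ with $S$ an MCS space.

An \emph{admissible} function is a sum $g=\sum\phi_\alpha(|A_\alpha\cdot|)$ with $A_\alpha$ closed and $\phi_\alpha$ smooth and increasing. Its differential has the form $-\sum\phi'_\alpha\cos|A'_\alpha\cdot|$. The scalar product of two such differentials is $\sum\phi'_\alpha\psi'_\beta\cos|A'_\alpha B'_\beta|$. A map with admissible components is \emph{regular} at $x$ if their pairwise scalar products at $x$ are negative and some direction increases all of them.

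\begin{thm}[Perelman \cite{P1,P2}; see \cite{K}]\label{per}
\leavevmode
\begin{enumerate}
\item A map is trivial at its regular points.
\item Let $Z_i\to Z$ be a pointed convergence without collapse. On bounded sets, the approximations $Z_i\to Z$ are $o(1)$-close to open embeddings. If $A_i\to A$ and $|A\cdot|$ is regular on the set considered, the embeddings can be chosen to carry $|A_i\cdot|$ to $|A\cdot|$.
\end{enumerate}
\end{thm}

\begin{thm}\label{top}
\leavevmode
\begin{enumerate}
\item \textup{(Siebenmann \cite{Si}; see \cite{K}.)} A proper map $f$ that is trivial at every point is a bundle. The same holds for a proper restriction to $\{g\le t\}$, as a bundle of pairs, if $(f,g)$ is trivial along $\{g=t\}$. The homeomorphism group of a compact MCS space is locally contractible.
\item \textup{(Dyer--Hamstrom \cite{DH}, Kim \cite{Kim}.)} Consider a proper map onto an open subset of $\R^m$ whose fibers have locally contractible homeomorphism groups. It is a bundle if it is \emph{completely regular}, meaning that each fiber is carried onto all sufficiently near fibers by homeomorphisms of arbitrarily small displacement.
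\item \textup{(Sullivan \cite{Su}; see \cite{TV}.)} A homeomorphism between Lipschitz manifolds without boundary of dimension $\ne4$ can be approximated by locally bi-Lipschitz homeomorphisms. In each dimension there is a closed hyperbolic manifold that, after removal of a point, immerses in Euclidean space of the same dimension.
\end{enumerate}
\end{thm}

Here a circle counts as a hyperbolic $1$-manifold.

\begin{proof}[Proof of Corollary \ref{cor} from Theorem \ref{main}]
The second case is clear. For the first, suppose $k+1$ pairwise obtuse points of $\Sigma_p$ all lie within $\pi/2$ of some $\xi$. By comparison, their directions at $\xi$ are pairwise obtuse. But a space of curvature $\ge1$ and dimension $k-2$ has at most $k$ such points. Hence $p\in X^\circ$.
\end{proof}

\section{Blow-ups}\label{blow}

\begin{lem}\label{F}
Let $p\in X^\circ$. There are $a_1,\dots,a_N\ne p$ and $\theta,c>0$ such that the following hold at every $x$ near $p$, where $F=(|a_1\cdot|,\dots,|a_N\cdot|)$.
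\begin{enumerate}
\item[(a)] More than $\nu_k(\theta)$ of the $a_i$ make mutual comparison angles $>\theta$ at $x$, and $\tilde\angle a_1xa_2>\pi/2+c$.
\item[(b)] $\max d_xF(w)\ge c|w|$ for all $w\in T_x$.
\end{enumerate}
In particular, $X^\circ$ is open.
\end{lem}

\begin{proof}
Lemma \ref{count} and the compactness of $\Sigma_p$ give points satisfying (a) and (b) at $p$. Condition (a) is open.

Suppose there are $x_i\to p$ and unit vectors $w_i\in T_{x_i}$ with $\limsup\max dF(w_i)\le0$. By Lemma \ref{count}, some component of $dF(w_i)$ is $\le-\sin\theta$. The quasigeodesics in the directions $w_i$ subconverge to a curve $\gamma$ with
\[\max(F(\gamma(t))-F(p))\le Ct^2,\qquad|p\gamma(t)|\ge t\sin\theta-Ct^2.\]
This contradicts (b) at $p$.
\end{proof}

Lift $F$ to $M$, and let $E$ be a ball about $\hat p$ of small constant radius. We only consider points at a definite distance from its boundary. For $x\in E$ and a scale $r$, the \emph{blow-up} at $(x,r)$ is
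\[(Y,b)=\lim\bigl(r^{-1}M,\ x,\ (F-F(x))/r\bigr).\]
The space $Y$ is nonnegatively curved and the components $b_i$ are distance-like. Put $Z=Z(x,r)=b(Y)\subset\R^N$ and $x_\infty=\lim x\in X$. By saturation, the class of blow-ups is closed under rescaling, change of base point and limits. It also contains the blow-ups of $X$ near $p$.

\begin{prop}\label{sub}
For every blow-up the following hold, with uniform constants.
\begin{enumerate}
\item $|\Delta b|\le C\max\Delta b$. If $u$ is the blow-up of a lifted distance function from any point other than $x_\infty$, then $|\Delta u|\le C|\Delta b|$.
\item $Z$ carries a metric, $C$-bi-Lipschitz to the Euclidean one, for which $b:Y\to Z$ is a submetry. In this metric $Z$ is a $k$-dimensional nonnegatively curved space without essential singular points.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: proof of (1).} Lift two distinct points of $Y$ to $M$ and extend a shortest path between them as a quasigeodesic. Let $s=\Delta b/d$. In the limit we get a curve $\gamma$ from $x_\infty$ with $F(\gamma(t))-F(x_\infty)\le ts+Ct^2$. By Lemma \ref{F}(b),
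\[|x_\infty\gamma(t)|\le Ct\max s+O(t^2).\]
Concavity of the lifted function likewise gives $-|x_\infty\gamma(t)|\le t\,\Delta u/d+O(t^2)$. Thus $-\Delta u\le C\max\Delta b$. Taking $u=b_i$ gives the first inequality, and exchanging the two points then gives the second.

It follows that $b^{-1}(z)=\{b\ge z\}=\{b\le z\}$ for $z\in Z$. Hence \emph{the fibers of $b$ are convex, and a quasigeodesic along which $b$ has initial derivative $\le0$ stays in its fiber.}

\emph{Step 2: $b$ is not linear and injective on any flat $\R^{k+1}\subset Y$.} Such a flat splits off, and we may assume that it passes through the base point. Lift its unit sphere continuously to $M$, by composing gradient flows that converge to the coordinate translations. Follow the radial curves from $x$ through these lifts up to a small constant time $t$.

A neighborhood of $x_\infty$ is Euclidean. So we may apply the Borsuk--Ulam theorem to continuous approximations of the endpoint map in a chart. This gives a unit vector $w$ such that the curves for $w$ and $-w$ end, in the limit, at the same point $q\in X$. Then
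\[F_i(q)-F_i(x_\infty)\le-t|b_i(w)|+Ct^2\quad\text{for all }i.\]
By Lemma \ref{F}(b), $|qx_\infty|\le Ct^2$, and hence $|b(w)|\le Ct$. Let $t\to0$.

\emph{Step 3: tangent cones.} Let $T=T_yY$ and write $b$ for $d_yb$. Put
\[V=b^{-1}(0),\qquad H=\{w\in T:\langle w,v\rangle\le0\text{ for all }v\in V\}.\]
These are convex cones, and $H$ contains the set $\Xi_i$ of ray directions of each $b_i$. We claim that $b:H\to b(T)$ is bijective, $\dim H=k$, and $|b(w)|\ge c|w|$ on $H$.

Let $w$ have least norm in its fiber, and suppose $\langle w,v\rangle>0$ for some $v\in V$. In a flat sector spanned by $v$ and $w$ we have $b(w+v)\ge b(w)$. The segment from $w+v$ to $w$, extended as a quasigeodesic, stays in the fiber while the norm continues to decrease. This contradiction shows $w\in H$.

The fibers of $b|_H$ are compact, since $V\cap H=0$. Let $w_1$ have largest norm in one of them, and let $w_2$ be another point of it. Extend a shortest path from $w_2$ to $w_1$ as a quasigeodesic of $H$. It stays in the fiber, because the $b_i$ are distance-like on $H$. The concave function $-\langle w_1,\cdot\rangle$ continues to decrease, so the norm exceeds $|w_1|$, a contradiction. Thus $b|_H$ is injective.

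At almost every $w\in H$, the cone $T_wH$ is Euclidean and $d_wb$ is linear on it \cite{P3}. It is injective there, since a kernel vector would start a quasigeodesic in a fiber. Step 2 gives $\dim H\le k$.

A ray with direction in $\Xi_i$ is continued by limits of shortest paths to $\hat a_i$. So $b_l$ has slope $\ge-\cos\tilde\angle a_ix_\infty a_l$ along it, and therefore $|\Xi_i\Xi_l|\ge\tilde\angle a_ix_\infty a_l$. Lemmas \ref{count} and \ref{F}(a) now complete the claim.

\emph{Step 4: $b$ is co-Lipschitz.} Let $z=b(y')$, $s=z-b(y)\ne0$ and $u=\min_i(b_i-z_i)$. The vector $\log_yy'$ satisfies $d_yb(\log_yy')\ge s$, so $|d_yb(\log_yy')|\le C|s|$ by (1). Step 3 gives $w$ with $d_yb(w)\ge s$ and $|w|\le C|s|$. Then $d_yu(w)\ge\max s\ge c|s|$. Hence $|\nabla u|\ge c$ off $b^{-1}(z)$, and the gradient flow of $u$ gives
\[\dist(y,b^{-1}(z))\le C|b(y)-z|.\]
In particular $Z$ is closed, and its dilations about $b(y)$ converge to $d_yb(T_yY)$.

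\emph{Step 5: the fibers are equidistant.} Let $S$ be a fiber and $y\in S$. For $e\in d_yb(T_yY)$, let $\|e\|_y$ be the norm of its preimage $w\in H_y$. We show that this does not depend on $y\in S$.

Let $y_t$ be a quasigeodesic with initial velocity $w$. Then $\dist(y_t,S)\ge t\|e\|_y-o(t)$. Let $q$ be a regular point of $S$. The cone $V_q=T_qS$ is Euclidean, so $T_qY=V_q\times H_q$. Concavity gives $d_qb(\log_qy_t)\ge te+o(t)$, and by (1) equality holds up to $o(t)$, uniformly in $q$. Comparison along the quasigeodesics from $q$ in $S$ gives
\[\dist(y_t,S)\le\dist(\log_qy_t,V_q)=t\|e\|_q+o(t).\]
Thus $\|e\|_y\le\|e\|_q$. In particular $\|e\|_q$ is the same at all regular points. Also $t\|e\|_q\le|qy_t|+o(t)$, and letting $q\to y$ and then $t\to0$ gives the opposite inequality.

Now let $\gamma$ be a unit speed shortest path starting in $S$, and let $y\in S$. By Step 4 and what we just proved, the function $t\mapsto\dist(y,b^{-1}(b(\gamma(t))))$ is Lipschitz with upper right derivative $\le1$. So the fibers are equidistant.

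The quotient is nonnegatively curved, and its metric is bi-Lipschitz to the Euclidean one by Step 4. It has dimension $k$ by Step 3. The $b_i$ descend to distance-like functions on $Z$. By (1), every direction in $Z$ increases one of them, and so makes an obtuse angle with some direction.
\end{proof}

\begin{lem}\label{lift}
If $E$ is small enough, $F$ is bi-Lipschitz on the corresponding ball of $X$. Moreover, there is a positive $\delta=o(1)$ such that for all $x,y\in E$ some $y'$ satisfies
\[|xy'|\le C|F(y')-F(x)|,\qquad|F(y')-F(y)|\le\delta|xy|.\]
\end{lem}

\begin{proof}
If the first assertion fails, some $k$-dimensional blow-up has a fiber containing a segment. At its midpoint the tangent cone splits off a line in $V$, contradicting $\dim H=k$.

For any $x,y$ there is $y_1$ with $|xy_1|\le C|\Delta F|+o(d)$ and $|F(y_1)-F(y)|=o(d)$. This follows from Step 4 if $d=o(1)$, and from the first assertion otherwise. Taking suprema, we bound both errors by $\delta d/2$. Repeat with $y_1$ in place of $y$ as long as $|xy_i|>4C|F(y_i)-F(x)|$. The distance to $x$ is at least halved each time, so the errors sum to at most $\delta d$. If the process never stops, take $y'=x$.
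\end{proof}

\section{Gluing of charts}\label{glue}

Let $E$ be a set with a doubling pseudometric $v$ and a map $G:E\to\R^N$. In this section and the next, balls and neighborhoods $N_r(\cdot)$ refer to $D=|\Delta G|+v$ unless otherwise stated. An \emph{$L$-chart} is a map $f$ from a subset of $E$ to $\R^m$ with
\[|\Delta f|\le L(|\Delta G|+v),\qquad|\Delta G|\le L(|\Delta f|+v).\]
A \emph{chart} is an $L$-chart for some constant $L$. To \emph{stretch} is to multiply $v$ by a constant $\ge1$. This changes neither the class of charts nor the bound on the doubling constant of $D$.

We need two cases. In the \emph{product case}, $E=P\times\R^m$, the pseudometric $v$ comes from $P$, and $G$ is the second projection. In the \emph{geometric case}, $E\subset M$ is as above, $G=F$, and one of the following holds:
\begin{itemize}
\item $m=k$, $v=\delta d$, and we put $\Lambda(x,r)=Z(x,r)$;
\item $k=4$, $m=3$, $v=\delta d+|\Delta F_1|$, and we put $\Lambda(x,r)=Z(x,r)\cap\{z_1=0\}$.
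\end{itemize}
We call $\Lambda(x,r)$ the \emph{leaf}. It is a topological $m$-manifold. In the second situation this holds because $b_1$ is regular by Lemma \ref{F}(a), so the leaf is an MCS space whose product with $\R$ is a $4$-manifold.

If $D(x,y)=O(r)$ and $v(x,y)=o(r)$, then Lemma \ref{lift} gives
\begin{equation}\label{leaf}
z:=\lim\Delta F/r\in\Lambda(x,r),\qquad Z(y,r)=Z(x,r)-z.
\end{equation}
Every point of the leaf arises in this way. Hence a chart induces, after rescaling, a bi-Lipschitz embedding of the corresponding part of the leaf into $\R^m$. This embedding is open by invariance of domain.

The next lemma is Sullivan's deformation theorem with Lipschitz parameters (cf.\ \cite{Su,SS,TV,Lu}). We include the construction, following \cite{EK,TV}, in order to check the uniformity.

\begin{lem}\label{sul}
For every $\e>0$ there is $\sigma=\sigma(m,\e)>0$ with the following property. Let $A\subset P\times\R^m$, and let $h$ be an $L$-chart on $N_r(A)$ with $|h-G|\le\sigma r$. Then $h|_A$ extends to an $L'$-chart on $P\times\R^m$ within $\e r$ of $G$, where $L'=L'(m,\e,L)$.
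\end{lem}

\begin{proof}
Each operation below is defined on embeddings uniformly close to the identity, with a threshold independent of $L$, and is continuous at the identity. It sends $L$-bi-Lipschitz embeddings to $L'$-bi-Lipschitz ones, and on these it is Lipschitz for the supremum metric. These properties are evident for composition, inversion, lifting, and conjugation by fixed bi-Lipschitz maps or by similarities.

\emph{Filling a ball.} Let $h$ be given on $S^{m-1}\times(-10,10)$. Let $T$ be the unit translation, and put $h_i=T^ihT^{-i}$. Let $\varsigma$ be a fixed piecewise linear map of the second coordinate $t$, equal to the identity for $t\le1$ and to $T$ for $t\ge2$. The commutator $\theta_i=\varsigma h_i\varsigma^{-1}h_i^{-1}$ is the identity for $t\le1/2$ and equals $h_{i+1}h_i^{-1}$ for $t\ge4$. So $\theta_4\cdots\theta_0h$ equals $h$ near $t=0$ and $T^5hT^{-5}$ near $t=5$. Extend it periodically to $t\ge0$. In polar coordinates with radius $e^{-t}$, this extends $h$ self-similarly over a ball.

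\emph{One handle.} Let $h$ be given on $\R^i\times B^l$, where $i+l=m$, and let it be the identity where $|x|_\infty\ge1$. We construct a homeomorphism $\hat h$ supported in $[-2,2]^i\times\bar B^l$ and equal to $h$ on $\R^i\times aB^l$, for a fixed small $a>0$. For $l=0$ there is nothing to do.

Otherwise, view $B^l$ as the Poincar\'e ball covering the manifold $Q$ of Theorem \ref{top}(3). Immerse $Q$ minus a small ball into $B^l$, so that the immersion inverts the covering on $2aB^l$. Pull $h$ back by the immersion, and extend it by the identity where $|x|_\infty\ge1$. Fill the one remaining $m$-cell as above. Lift the resulting homeomorphism of $\R^i\times Q$ to $\R^i\times B^l$, and conjugate it by
\[J(x,y)=(\min\{1,2(1-|y|)\}\,x,\ y).\]
On $[-3,3]^i\times B^l$, the differential of $J$ multiplies lengths in the Euclidean--hyperbolic product metric by a factor comparable to $1-|y|$. So the conjugate is uniformly bi-Lipschitz, has displacement $O(1-|y|)$, and extends by the identity. The Lipschitz dependence on $h$ also persists. This defines $\hat h$. The Alexander isotopy $\hat h^t(u)=t\hat h(u/t)$ has the same bounds and is Lipschitz in $t\in[0,1]$.

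\emph{All handles.} Let $r=1$ and $\gamma_i=4^{-i-1}$. Take a cubical grid of mesh much smaller than $\gamma_m$. For an $i$-face $e$, choose a uniformly Lipschitz function $\chi_e:P\to[0,1]$ that is $1$ where $\dist(\{s\}\times e,A)\le\gamma_i$ and $0$ where this distance is $\ge2\gamma_i$. If $\chi_e(s)>0$, then $\chi_{e'}(s)=1$ for all proper faces $e'$ of $e$.

Inductively, suppose $h_s=h(s,\cdot)$ is the identity on a fixed neighborhood of each face $e'$ of dimension $<i$ with $\chi_{e'}(s)=1$. Choose thin disjoint handles around the $i$-faces, with ends in these neighborhoods, missing a smaller neighborhood of the $(i-1)$-skeleton. In the handle of $e$, compose $h_s$ on the left with the inverse of $\hat h_s^{\chi_e(s)}$. This gives the inductive hypothesis for $i+1$.

After $m+1$ steps we have a global Lipschitz family of bi-Lipschitz homeomorphisms $H_s$ with $H_sh_s(u)=u$ for $(s,u)\in A$. The required chart is $H_s^{-1}(u)$.
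\end{proof}

Consider the following extension property, where $r$ is a scale in the geometric case.

\begin{itemize}
\item[(E)] For all constants $K\ge1$ and $\e>0$ there is a constant $\sigma>0$, unchanged by stretching, such that the following holds. Let $f_0$ be an $L$-chart on $B\supset N_{2r}(A)$ with $|\Delta G|\le K(|\Delta f_0|+v)+r/2$. Let $f_1$ be an $L$-chart on $N_{2r}(A)$ with $|f_1-f_0|\le\sigma r$. Then $f_1|_A$ extends to an $L'$-chart on $B$ within $\e r$ of $f_0$, where $L'$ does not depend on $A,B,r,f_0,f_1$.
\end{itemize}
It is essential that $\sigma$ does not depend on $L$.

\begin{lem}\label{whit}
Assume \textup{(E)}. For all constants $K,\e$ there is a constant $\sigma>0$, unchanged by stretching, with the following property. Let $E'\subset E$, and let $\rho\ge0$ be a $1$-Lipschitz function that is bounded on $E'$, and $o(1)$ there in the geometric case. Let $\pi$ be defined on $\bigcup_{x\in E'}\bar B(x,\rho(x)/2)$ and satisfy
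\begin{equation}\label{coarse}
|\Delta\pi|\le KD,\qquad|\Delta G|\le K(|\Delta\pi|+v)+\sigma(\rho(x)+\rho(y)).
\end{equation}
Suppose that for each $x\in E'$ with $\rho(x)>0$ there is an $L$-chart $f_x$ on $B(x,\rho(x)/2)$ with $|f_x-\pi|\le\sigma\rho(x)$. Then there is an $L'$-chart $f$ on $E'$ with $|f-\pi|\le\e\rho$.
\end{lem}

\begin{proof}
Choose a maximal family $x_\alpha\in E'\cap\{\rho>0\}$ with $D(x_\alpha,x_\beta)\ge\min(\rho_\alpha,\rho_\beta)/10$, where $\rho_\alpha=\rho(x_\alpha)$. The balls $B(x_\alpha,\rho_\alpha/10)$ cover $E'\cap\{\rho>0\}$. By doubling, we can color the $x_\alpha$ with a bounded number $l$ of colors so that the balls $B(x_\alpha,\rho_\alpha/2)$ of one color are disjoint.

Fix $1/4=t_1>\dots>t_l=1/10$. Let $O_i$ be the union of the balls $B(x_\alpha,t_i\rho_\alpha)$ of color $\le i$, and define $O_i'$ likewise with $(t_i+t_{i+1})/2$ in place of $t_i$. We construct charts $g_i$ on $O_i$ with $|g_i-\pi|\le\sigma_i\rho$.

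For $x_\beta$ of color $i+1$, apply (E) with
\[f_0=f_{x_\beta},\qquad f_1=g_i,\qquad A=O'_i\cap B(x_\beta,\rho_\beta/3),\qquad r=c\rho_\beta.\]
The resulting charts on the balls $B(x_\beta,\rho_\beta/3)$, together with $g_i|_{O_i'}$, define $g_{i+1}$. A pair of points of $O_{i+1}$ with $D<c\max\rho$ lies in one of these pieces. For all other pairs, the chart inequalities follow from \eqref{coarse} and the closeness to $\pi$.

The constants $\sigma_l,\dots,\sigma_1,\sigma$ are chosen in this order, independently of $L$. Finally put $f=g_l$ where $\rho>0$ and $f=\pi$ elsewhere. Pairs involving a point with $\rho=0$ are again covered by \eqref{coarse}.
\end{proof}

\begin{lem}\label{ext}
Property \textup{(E)} holds in both cases.
\end{lem}

\begin{proof}
Put $r'=r/(20K)$.

In the product case let $\tilde f_0(s,u)=(s,f_0(s,u))$. After stretching by $L$, invariance of domain shows that $f_1\circ\tilde f_0^{-1}$ is defined on $N_{r'}(\tilde f_0(A))$. Extend it from $\tilde f_0(A)$ by Lemma \ref{sul}, and compose with $\tilde f_0$.

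In the geometric case let $P=(E,v)$ and $\tilde f_0(x)=(x,f_0(x))\in P\times\R^m$. The map $f_1\circ\tilde f_0^{-1}$ is a chart on $\Gamma=\tilde f_0(N_{2r}(A))$. Extend it to a Lipschitz map $\pi$ on $P\times\R^m$. Now stretch $P$ by a large constant $\lambda$, and let $\rho$ be the new distance to $\Gamma$.

Let $w\in N_{r'}(\tilde f_0(A))$ with $\rho=\rho(w)>0$. Choose $\tilde f_0(x)\in\Gamma$ within $2\rho$ of $w$. The hypothesis on $f_0$ gives $B(x,r)\subset N_{2r}(A)$. It also shows that the embedding of $\Lambda(x,\rho)$ induced by $f_0$ covers $B(0,9)$. Let $T$ be the bi-Lipschitz transition map, defined on this ball, to the embedding induced by $f_1$. Then
\[f_w(s,u)=f_1(x)+\rho\,T\bigl((u-f_0(x))/\rho\bigr)\]
is an $L^2$-chart on $B(w,\rho/2)$. For $(s,u)$ in this ball there is $x'$ with
\[v(x,x')=o(\rho),\qquad f_0(x')=u+o(\rho),\qquad f_1(x')=f_w(s,u)+o(\rho).\]
So the \emph{unstretched} distance from $(s,u)$ to $\tilde f_0(x')$ is at most $4\rho/\lambda$.

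Consequently $|f_w-\pi|\le C\rho/\lambda$ and $|\pi(s,u)-u|\le\sigma r+C\rho/\lambda$. Moreover, $\pi$ satisfies \eqref{coarse} with error coefficient $C/\lambda$. The constants here depend on $L$ but not on $\lambda$.

For large $\lambda$, Lemma \ref{whit} in the product case gives a chart $h$ on $N_{r'/2}(\tilde f_0(A))$. It agrees with $\pi$ on $\Gamma$ and satisfies $|h(s,u)-u|\le3\sigma r$. Extend it from $\tilde f_0(A)$ by Lemma \ref{sul}, and compose with $\tilde f_0$. The required $\sigma$ depends only on $m$, $K$ and $\e$.
\end{proof}

\section{Proof of the main theorem}\label{prf}

\begin{prop}\label{chart}
For $v=\delta d$, there is a chart with values in $\R^k$ on a ball of constant radius about $\hat p$.
\end{prop}

\begin{proof}
If $k\ne4$ we work with $m=k$. If $k=4$ we work with $m=3$ and $v=\delta d+|\Delta F_1|$; a chart $f$ in that sense gives the required chart $(F_1,f)$. Thus $m\ne4$.

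Consider pairs $(x,r)$ with $x_\infty=p$ and $r$ a scale. Call such a pair \emph{good} if $B(x,r/L)$ has an $L$-chart for some constant $L$. By saturation it suffices to show that all pairs are good. Suppose not.

\emph{Step 1: an extremal bad pair.} By Proposition \ref{sub}, the set $\Omega(x,r)=Z(x,r)-\R^N_{\ge0}$ is closed and convex, and $Z(x,r)$ is its set of maximal points. Semiconcavity of $F$ shows that $\Omega(x,r)$ grows as $r$ decreases. The quantity
\[\mu(x,r)=\int_{\R^N}e^{-|w|^2}\dist(w,\Omega(x,r))\,dw\]
strictly decreases when $\Omega$ strictly grows. For a large constant $C$, it is the limit of
\[\mu_j(x,r)=\int_{\R^N}e^{-|w|^2}\min_{|xy|\le C|w|r}\bigl|(w-\Delta F/r)_+\bigr|\,dw.\]
By saturation, $\mu$ attains its minimum $\mu_0$ over the bad pairs, say at $(x_0,r)$. The pair $(x_0,r/L)$ is bad for every constant $L$. So $\Omega_0=\Omega(x_0,r)$ is a cone, and so are $Z_0=Z(x_0,r)$ and $\Lambda_0=\Lambda(x_0,r)$.

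Rescale so that $r=1$, and let $F(x_0)=0$. Let $W\cong\R^l$ be the space of vectors in $\Lambda_0$ whose translations preserve $\Omega_0$. If $z\in\Lambda_0\setminus W$, then $\Omega_0-z\supsetneq\Omega_0$. By \eqref{leaf} and minimality, $z$ is represented by a good pair. Hence $\Lambda_0\setminus W$ is a Lipschitz manifold.

\emph{Step 2: there is a bi-Lipschitz homeomorphism $\psi:\Lambda_0\to\R^m$.} The map $d_0b$ is a homogeneous homeomorphism from the tangent cone $T_0Z_0$ onto $Z_0$. For $e\in W$, a midpoint of the preimages of $\pm e$ has $b\ge0$, so it is the vertex. Therefore $T_0Z_0=\R^l\times C(\Sigma')$, with $\R^l$ corresponding to $W$. If $\Sigma'$ is nonempty, it has radius $>\pi/2$ and is a sphere.

Let $S$ be the link of $\Lambda_0\cap W^\perp$. If $m=k$, then $S\cong\Sigma'$. Otherwise $S$ is the level set $\{|\Xi_1\cdot|=\pi/2\}$ in $\Sigma'$. The function $|\Xi_1\cdot|$ exceeds $\pi/2$ somewhere, and its only critical point with value $\ge\pi/2$ is its maximum. So the open cone over $S$ is a manifold of dimension $\le3$. In both cases $S\cong S^{m-l-1}$.

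We may assume $S\ne\emptyset$, and we use a device of Siebenmann--Sullivan \cite{SS}. In the upper half-space model, $\Lambda_0\setminus W=\mathbb H^{l+1}\times S$. The product metric is locally comparable to the Euclidean metric divided by the distance to $W$. Let $Q$ be a closed hyperbolic $(l+1)$-manifold. By Theorem \ref{top}(3), a product homeomorphism $Q\times S\to Q\times S^{m-l-1}$ has a bi-Lipschitz approximation.

The lift of this approximation is a homeomorphism $\Lambda_0\setminus W\to\R^m\setminus\R^l$ that moves the $\mathbb H^{l+1}$-coordinate by a bounded amount. It is uniformly bi-Lipschitz on pairs whose distance is small compared with their distance to $W$. The bound on the displacement handles all other pairs. Extending by the identity on $W$ gives $\psi$. We further extend $\psi$ to a Lipschitz map on $\R^N$.

\emph{Step 3: a coarse chart.} Fix a small constant $\e$ and stretch by $1/\e$. Put
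\begin{align*}
\tau(y)&=\inf\{t\in(0,1]:\mu_j(y,t)\ge\mu_0-\e\},\\
\rho(x)&=\inf_{y\in B(x_0,1)}\bigl(D(x,y)+\tau(y)\bigr),
\end{align*}
with $\inf\emptyset=\infty$. Then $\tau(x_0)=o(1)$, and $\rho$ is $1$-Lipschitz.

Let $y\in B(x_0,1)$ and $D(x,y)+\tau(y)\le2t\le20$ with $t>0$. Put $z_0=\lim(F(x)-F(y))/t$. We claim the following, with $\varkappa\to0$ as $\e\to0$.
\begin{enumerate}
\item[(i)] There is an open embedding $\iota:\Lambda(x,t)\cap B(0,1)\to\Lambda_0$ with $|\iota(z)-z-z_0|\le\varkappa$.
\item[(ii)] If also $x\in B(x_0,1)$ and $\tau(x)\le2t$, then $\dist(z_0,W)\le\varkappa$.
\end{enumerate}
Indeed, take counterexamples with $\e\to0$. By saturation, a limit of their blow-ups is realized by a configuration with $\mu(y,3t)\ge\mu_0$, and with $v(x_0,y)=o(1)$ and $v(x,y)=o(t)$ before stretching. By \eqref{leaf} and monotonicity,
\[\Omega(y,3t)\supset\Omega(y,30)\supset\Omega_0.\]
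So equality holds, and $Z(x,t)=Z_0-z_0$ with $z_0\in\Lambda_0$. Now Theorem \ref{per}(2), respecting $b_1$ when $k=4$, gives (i) far out in the sequence. Under the hypothesis of (ii) we also have $\Omega(x,t)=\Omega_0$, so $z_0\in W$. This proves the claim.

Let $\bar F$ be the $W^\perp$-component of $F$. By (ii),
\[|\bar F(y)-\bar F(y')|\le\varkappa\,(D(y,y')+\tau(y)+\tau(y'))\]
for $y,y'\in B(x_0,1)$. Define, coordinatewise in $W^\perp$,
\[\zeta(x)=\inf_{y\in B(x_0,1)}\bigl[\bar F(y)+\varkappa(D(x,y)+\tau(y))\bigr].\]
Then $\zeta$ is $C\varkappa$-Lipschitz, and $|\zeta(y)-\bar F(y)|\le C\varkappa\tau(y)$. For $x,y,t$ as above, with $w_y=F(y)-\bar F(y)\in W$, this gives
\begin{equation}\label{shift}
F(x)-\zeta(x)=w_y+F(x)-F(y)+O(\varkappa t).
\end{equation}
By (i), $F(x)-\zeta(x)$ lies within $C\varkappa\rho(x)$ of $\Lambda_0$. Hence $\pi=\psi\circ(F-\zeta)$ satisfies \eqref{coarse} on $B(x_0,1/2)$, with $K$ independent of $\e$ and with error coefficient $C\varkappa$.

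\emph{Step 4: local charts close to $\pi$.} Let $x\in B(x_0,1/10)$ and $t=\rho(x)>0$. Every $x'\in B(x,3t/4)$ has $\tau(x')\ge t/4$. Thus $\mu(x',t/5)<\mu_0$, and $(x',t)$ is good. In particular $\Lambda(x,t)\cap B(0,3/4)$ is a Lipschitz manifold.

Choose $y$ and $\iota$ as in (i). By Theorem \ref{top}(3), the embedding
\[z\longmapsto\lim\bigl(\psi(w_y+t\iota(z))-\pi(x)\bigr)/t\]
of this manifold is $\varkappa$-close to a locally bi-Lipschitz embedding $T$. Extend $T$ from the part in $\bar B(0,0.7)$ to a Lipschitz map on $\R^N$. Put
\[\pi'(x')=\pi(x)+t\,T\bigl((F(x')-F(x))/t\bigr).\]
By \eqref{shift}, $|\pi'-\pi|\le C\varkappa t$ at all points with $v(x,\cdot)=o(t)$ and $|F-F(x)|\le0.6t$.

The corresponding compact part of the leaf is covered by finitely many of the charts given by goodness. Compose each of them with its transition map to $T$. The resulting charts agree with $\pi'$ up to $o(t)$ wherever $v(x,\cdot)=o(t)$. Let $\rho'$ be a small constant multiple of $t$, given by a Lebesgue number of this cover. By saturation, for a large constant $L$, after stretching by $L$, Lemma \ref{whit} applies to $\pi'$, $\rho'$ and the set
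\[E_x=\{|F-F(x)|<t/2,\ v(x,\cdot)<t/L\}.\]
Enlarging $L$, we obtain an $L$-chart on $E_x$ within $C\varkappa t$ of $\pi$, where $C$ depends on neither $x$ nor $\e$.

By saturation, one $L$ works for all $x$. Stretch by $L$, so that $B(x,\rho(x)/2)\subset E_x$. If $\e$ was chosen small enough, Lemma \ref{whit} applies to $\pi$ and $\rho$. It gives a chart on the set that was $B(x_0,1/10)$ before this last stretching. Thus $(x_0,1)$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{local}]
Openness of $X^\circ$ is part of Lemma \ref{F}. If the rest fails, there is a sequence $M_j\to X$ such that $M_j$ has no fibration as required with $L=j$.

For each $p\in\bar U$, Proposition \ref{chart} gives a chart $\phi_p$ near $\hat p$. By Lemma \ref{lift}, its limit $\phi_p^\infty$ is a bi-Lipschitz coordinate system near $p$. So $(\phi_p^\infty)^{-1}\circ\phi_p$ is a map to $X$ converging to the identity. Choose finitely many of these maps whose domains, somewhat shrunk, cover $\bar U$.

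Let $F,F'$ belong to two of the chosen points. Proposition \ref{sub}(1) and Lemma \ref{lift} give $|\Delta F'|\le C|\Delta F|+o(1)d$ on the overlap. After enlarging $\delta=o(1)$, the notion of a chart for $v=\delta d$ is therefore the same for both.

We glue the maps one at a time. In the coordinates $\phi^\infty_p$, the map already constructed and the new map are charts that differ by $o(1)$ on their overlap. Apply (E), with $m=k$ and a scale $r$ much larger than this difference. It modifies the new map so that it agrees with the old one on a slightly smaller overlap. After finitely many steps we have a map $f$ over a neighborhood of $\bar U$. It converges to the identity and is a chart in each coordinate system.

On every blow-up, $f$ induces the submetry $Y\to Z$ followed by a bi-Lipschitz embedding of $Z$ into $\R^k$. This embedding is open and closed, hence onto. By saturation, $(F,f)$ is $\eta$-tame in the sense of Section \ref{triv} for every constant $\eta>0$, with fixed $N$ and $L$. So $f$ is uniformly Lipschitz and open, and by Theorem \ref{tame} it is trivial at every point. It is proper over $U$, hence a bundle by Theorem \ref{top}(1). This is a contradiction.
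\end{proof}

\section{Local triviality}\label{triv}

In this section $M$ is a single $n$-dimensional Alexandrov space, and balls refer to its metric.

Fix $N$, $m$ and $L\ge1$. A \emph{model} is a pointed nonnegatively curved space $Y$ of dimension $\le n$, with maps $b:Y\to\R^N$ and $f:Y\to\R^m$ vanishing at the base point, such that:
\begin{itemize}
\item the $b_i$ are distance-like, and $|\Delta b|\le L\max\Delta b$;
\item $b$ and $f$ factor through one submetry $Y\to Z$, inducing an $L$-bi-Lipschitz embedding $Z\to\R^N$ and an $L$-bi-Lipschitz homeomorphism $Z\to\R^m$.
\end{itemize}
Models form a compact class.

Let $O\subset M$ be open, and let $F$ consist of distance functions from points $a_\alpha\notin O$. We call $(F,f)$ \emph{$\eta$-tame} if, locally uniformly in $x\in O$ and for all sufficiently small $r$, the rescaling
\[\bigl(r^{-1}M,\ x,\ (F-F(x))/r,\ (f-f(x))/r\bigr)\]
is $\eta$-close to a model. For small $\eta$, the inequalities valid in models then hold locally up to an error $\varkappa(\eta)d$. By iteration, $f$ is locally $2L$-Lipschitz and $(2L)^{-1}$-open.

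\begin{thm}\label{tame}
There is $\eta=\eta(n,m,N,L)>0$ such that if $(F,f)$ is $\eta$-tame, then $f$ is trivial at every point.
\end{thm}

Call a closed set $S$ \emph{conical in $\bar B(x,t)$} if $S\cap\bar B(x,t)$ is a closed cone with base $S\cap\partial B(x,t)$. The cone over the empty set is a point.

\begin{lem}\label{shrink}
Suppose $S\cap\bar B(x,t)\ne\emptyset$ and $|x\cdot|$ is a trivial bundle on $S$ over $[t/4,t]$. Suppose also that $K=S\cap\bar B(x,t/2)$ lies in an open subset of $S\cap B(x,t)$ homeomorphic to an open cone over a compact space. Then $S$ is conical in $\bar B(x,t)$.
\end{lem}

\begin{proof}
Using the product structure, we can push the open cone into any neighborhood of $K$ while fixing $K$. Radial compression in the cone then shrinks $K$ to arbitrarily small diameter, with support in that neighborhood. By Bing's shrinking criterion \cite{Da}, $S\cap\bar B(x,t)$ is homeomorphic, relative to the base, to its quotient by $K$. This quotient is the closed cone.
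\end{proof}

We use the following reduction twice. A continuous family $f_\tau$, $\tau\in\R$, is called trivial at $x$ if $(f_\tau,\tau)$ is trivial along $\{x\}\times\R$. Fix $\gamma>0$. Every $x$ has a radius $r(x)>0$ such that each $x'$ with $0<|xx'|<r(x)$ has a point $x^*$ with
\[|x'x^*|=|xx'|,\qquad\tilde\angle xx'x^*\ge\pi-\gamma.\]
Take the largest such radius not exceeding a small constant. Then the sets $\{r\ge\mathrm{const}\}$ are closed.

Let $\Phi:O\to\R^m$ be continuous, and let $\mathcal F$ be a class of families with each $f_\tau-\Phi$ being $\gamma/10$-Lipschitz. Assume that for every family in $\mathcal F$,
\begin{equation}\label{add}
\begin{gathered}
(f_\tau,|x\cdot|)\text{ is trivial at }x'\text{ whenever}\\
0<|xx'|<r(x)\quad\text{and}\quad|\Phi(x')-\Phi(x)|<\gamma|xx'|.
\end{gathered}
\end{equation}
Let $\B$ be the closure of the set of points at which some member of $\mathcal F$ is not trivial. If $\B\ne\emptyset$, Baire's theorem lets us shrink $O$, keeping $\B\ne\emptyset$, so that $r>\operatorname{diam}O$ on $\B$. The points $x'$ in \eqref{add} form an open set, which therefore misses $\B$. Hence
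\begin{equation}\label{hor}
|\Delta\Phi|\ge\gamma d\quad\text{on }\B.
\end{equation}

\begin{lem}\label{red}
In this situation, the following condition implies $\B=\emptyset$.
\begin{itemize}
\item[(C)] For all $x\in\B$ and all small $t$, every fiber $f_\tau^{-1}(y)$ that misses $\B\cap\bar B(x,t)$ is conical in $\bar B(x,t)$, provided $|y-f_\tau(x)|$ is small enough in terms of $x$ and $t$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{hor}, each fiber contains at most one point of $\B$. By \eqref{add} and Theorem \ref{top}(1), a fiber through $x'\in\B$ is conical in the balls about $x'$. If $x'\in\B$ and $|y-f_\tau(x)|\ll t$ with $y=f_\tau(x')$, then $|xx'|\ll t$ by \eqref{hor}. Lemma \ref{shrink}, applied with the open cone in $B(x',3t/4)$, shows that this fiber is conical in $\bar B(x,t)$. So (C) holds for all nearby fibers, whether or not they meet $\B$.

Consider $(f_\tau,\tau)$ on $\bar B(x,t)\times\R$, over a small neighborhood of $(f_{\tau_0}(x),\tau_0)$. Its fibers are closed cones over a compact MCS space. We check complete regularity. At a fiber missing $\B$, this is Theorem \ref{top}(1). At a fiber through $x'\in\B$, remove a tiny ball about $x'$, trivialize the rest by Theorem \ref{top}(1), and extend over the ball by coning. By Theorem \ref{top}(2) the map is a bundle. So every family in $\mathcal F$ is trivial at every point.
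\end{proof}

Below, $(m,\e)$-strainers $(a_i,b_i)$ are defined by the usual inequalities on the angles between all shortest paths. This is an open condition.

\begin{prop}\label{str}
There is $\e_m=\e_m(n)>0$ with the following property. If $\chi$ is the distance map of an $(m,\e_m)$-strainer at $x$, and each $f_\tau-\chi$ is $\e_m$-Lipschitz near $x$, then the family $f_\tau$ is trivial at $x$.
\end{prop}

\begin{proof}
We use downward induction on $m$. For $m>n$ there are no such strainers. Choose $\e_m\ll\gamma\ll\e_{m+1}$. The map $\Phi$ with components
\[\Phi_i=\chi_i+2\e_m\sum_l|b_l\cdot|\]
is regular, and hence trivial by Theorem \ref{per}(1). Let $\mathcal F$ consist of all families with each $f_\tau-\Phi$ being $\gamma/10$-Lipschitz. For $x,x'$ as in \eqref{add}, the pair $(x,x^*)$ completes the strainer to an $(m+1,\e_{m+1})$-strainer at $x'$. So \eqref{add} holds by induction, and it remains to check (C).

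Write $f_\tau-y=\Phi+\zeta$. Let $x_0$ minimize $|\Phi+\zeta|$ on $\B\cap\bar B(x,t)$. For $x'$ in this set, \eqref{hor} gives
\[|\Phi+\zeta|(x')\ge0.45\gamma|x'x_0|,\qquad|\zeta(x')-\zeta(x_0)|\le0.1\gamma|x'x_0|.\]
Hence the zero sets of $\Phi+(1-s)\zeta+s\zeta(x_0)$, $0\le s\le1$, all miss $\B\cap\bar B(x,t)$. They satisfy the condition in \eqref{add} on $\partial B(x,t)$. By Theorem \ref{top}(1), their intersections with $\bar B(x,t)$ are homeomorphic as pairs.

The last of them is a fiber of $\Phi$ close to the fiber through $x$. Since $\Phi$ is trivial everywhere, these two fibers are homeomorphic as pairs, and the latter is conical.
\end{proof}

The next lemma is a variant of Perelman's construction \cite{P2}.

\begin{lem}\label{conc}
For any $x\in M$ and $\lambda>0$, there is a $(-\lambda)$-concave admissible function $h_x$ near $x$, whose coefficients $\phi'_\alpha$ have sum at most $2$, such that $-1.1|x\cdot|\le h_x\le-0.9|x\cdot|$.
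\end{lem}

\begin{proof}
By Lemma \ref{count}, for small $\theta$ there are $l=\nu_n(\theta)+1$ finite subsets $A_\beta$ of a small sphere about $x$ with two properties. The directions to each $A_\beta$ are $1/10$-dense in $\Sigma_x$, and points of different $A_\beta$ make comparison angles $>\theta$ at $x$. Put
\[h_x=\frac1l\sum_\beta\phi(|A_\beta\cdot|-|A_\beta x|),\qquad\phi(t)=t-Kt^2.\]
In any direction at a point near $x$, some $|A_\beta\cdot|$ has derivative of absolute value $\ge\sin\theta$. So $h_x$ is $(C-2K\sin^2\theta/l)$-concave near $x$. Take $K$ large. The remaining assertions hold on a small enough ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
We use downward induction on $m$. For $m>n$ there are no models. We apply the reduction to $\Phi=f$, with $\mathcal F$ consisting of the constant family $f$.

\emph{Step 1: verification of \eqref{add}.} We claim that, for small $\gamma$ and $\eta$, the pair
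\[\bigl((F,|x\cdot|,|x^*\cdot|),\ (f,|x\cdot|)\bigr)\]
is $\eta(n,m+1,N+2,2L)$-tame near $x'$. Take a limit of rescalings near $x'$ as $\gamma$, $\eta$ and $|xx'|$ tend to $0$. We obtain a model $Y=\R\times Y'$ in which the two new functions become $\pm t$, where $t$ is the coordinate on $\R$.

We have $|F(x)-F(x')|\le\varkappa|xx'|$. So by semiconcavity, $b$ is nondecreasing along the rays pointing toward $x$. The inequality $|\Delta b|\le L\max\Delta b$ then makes $b$ constant along the $\R$-factor. Thus the limit is a model with quotient $Z\times\R$. This proves the claim, and \eqref{add} follows by induction.

Fix such a $\gamma$, small also in terms of $L$ and $\e_{m+1}$, and put $R=100L/\gamma$. Suppose $\B\ne\emptyset$. We will specify $\lambda$ in Step 4. By Baire's theorem we may assume that Lemma \ref{conc} holds with a common radius at all points of a dense subset $\B'\subset\B$.

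\emph{Step 2: reduction of \textup{(C)} to one scale.} Let $f^{-1}(y)$ be as in (C), and let $s>0$ be the distance from $y$ to $f(\B\cap\bar B(x,t))$. Choose $x_0\in\B'$ with $|f(x_0)-y|\le2s$. Both $s$ and $|xx_0|$ are as small as we wish.

All fibers over $B(y,s)$ meet $\bar B(x,t)$ in homeomorphic pairs. So it suffices to find $y'\in B(y,s)$ such that $S=f^{-1}(y')$ is conical in $\bar B(x_0,2Rs)$. Indeed, by \eqref{add}, $S$ is then conical in $\bar B(x_0,3t/4)$, and Lemma \ref{shrink} applies.

Rescale so that $s=1$ and $f(x_0)=0$. The pairs consisting of a model and a point $y$ with $|y|\le2$ form a compact set. So it is enough to find $y'$ when $(M,x_0,F,f,y)$ is close enough to one fixed such pair. This determines $\eta$.

\emph{Step 3: deformation of the fiber.} In the fixed model, choose $y'\in B(y,1/2)$ such that the corresponding point $z\in Z$ is regular and $b$ is differentiable at $z$. The unit vectors $\nabla_zb_\alpha$ positively span $T_zZ=\R^m$. Hence there are nonnegative combinations $u_0,\dots,u_m$ of the $b_\alpha-b_\alpha(z)$ whose gradients $e_0,\dots,e_m$ are the vertices of a regular simplex in the unit sphere. Use the same letters for the corresponding combinations of the $F_\alpha$. Define $\varphi$ by
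\[\langle e_i-e_0,\varphi\rangle=u_i-u_0,\qquad i=1,\dots,m.\]
Differences of $m+1$ mutually obtuse functions are also used in \cite{JY}.

At each point $q\in Y$ over $z$, the differential of the submetry is a projection $T_qY=\R^m\times V\to\R^m$. Choose points near $q$ in the directions $\pm\nabla_zb_\alpha$ and in the coordinate directions, and lift them to $M$. Near a lift of $q$, the directions to these points have almost the same mutual angles as in $\R^m$. The direction to $a_\alpha$ is almost opposite to the one corresponding to $\nabla_zb_\alpha$.

Cover a compact part of the fiber by finitely many such neighborhoods. For any given $\e>0$ we get $\vartheta>0$ such that, if $M$ is close enough to the model, the following hold on $O'=B(x_0,4R)\cap\{|f-y'|<\vartheta\}$:
\begin{itemize}
\item locally there is an $(m,\e)$-strainer map $\chi$ such that $\varphi-\chi$ and $F-d_zb\circ\varphi$ are $\e$-Lipschitz;
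\item the scalar products of $u_0,\dots,u_m$ are less than $-1/(2m)$.
\end{itemize}
We also take $\vartheta$ so small that, in the model, $\varphi$ vanishes on $\{|f-y'|\le\vartheta\}$ only over $z$.

By tameness, $\varphi|_{S\cap O'}$ has supremum and Lipschitz constant at most $\varkappa(\eta)$. Extend it to a map $\zeta$ with similar bounds, and put
\[S_\tau=\{\varphi=\tau\zeta\}\cap O',\qquad0\le\tau\le1.\]
On these sets, $|f-y'|$ and $|u_i|$ tend to $0$ as $M$ approaches the model.

We claim $S_1=S$ in $B(x_0,3R)$. Suppose $q\in S_1\setminus S$. By openness there is $q'\in S$ with $|qq'|\le2L|f(q)-y'|$. For this pair $|\Delta\varphi|=|\Delta\zeta|\le\varkappa d$. Hence $|\Delta F|\le\varkappa d$ and $|\Delta f|\le\varkappa d$, a contradiction.

By Proposition \ref{str}, the family $\varphi-\tau\zeta$ is trivial on $O'$. Where $|x_0\cdot|\ge R/4$, the derivative of $F$ toward $x_0$ is $\ge-C\gamma$, so that of $\chi$ has norm $\le C\gamma$. There $x_0$ completes the strainer to an $(m+1,\e_{m+1})$-strainer, and $(\varphi-\tau\zeta,|x_0\cdot|)$ is trivial too. By Theorem \ref{top}(1), it suffices to show that $S_0$ is conical in $\bar B(x_0,2R)$. It meets this ball, because $S$ does by openness.

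\emph{Step 4: $S_0$ is conical.} Put $g_i=Ku_i+h$, where $h$ is the rescaled function $h_{x_0}$. Choose $K$, depending on the model, so that the scalar products of the $g_i$ are negative on $O'$. Only finitely many models are needed in Step 2. So $\lambda$ can be chosen in advance to make all the $g_i$ strictly concave on $B(x_0,10R)$.

A point of $S_0$ at which $(g_0,\dots,g_m)$ is not regular is a maximum point of the strictly concave function $g=\min_ig_i$. Hence there is at most one such point. On $O'$ we have $S_0=\{g_0=\dots=g_m\}$, and $|g-h|\le1$ on $S_0$. The set $S_0\cap\{g\ge-3R/2\}$ is therefore compact. It lies in $B(x_0,2R)$ and contains $S_0\cap\bar B(x_0,R)$.

Regular maps are open, so the maximum of $g$ on this set is attained at the one nonregular point. Away from that point, $g|_{S_0}$ is a bundle by Theorems \ref{per}(1) and \ref{top}(1). Thus $S_0\cap\{g>-3R/2\}$ is an open cone over a compact space, and Lemma \ref{shrink} shows that $S_0$ is conical in $\bar B(x_0,2R)$.

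This proves (C), and Lemma \ref{red} completes the proof.
\end{proof}

\end{document}
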